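\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\res}[1]{\langle #1\rangle}
\title{The boundary of Hurwitz schemes at wild primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Our aim is to decide which actions of a finite group $G$ on a stable curve in characteristic $p$ are limits of actions on smooth curves, when $p$ is allowed to divide the order of $G$. When it does not, Ekedahl \cite{Ek} showed that the limits are the admissible actions, and that these form a smooth proper stack in which the smooth curves are dense. At a wild prime smoothness of the stack is lost, but the question of what lies in the boundary remains. We answer it, for every $p$, for actions which are free on a dense open set and whose stabilisers have cyclic Sylow $p$-subgroups of arbitrary order (Theorem \ref{main}). There are now two answers. Such an action is a limit of smooth curves of characteristic $0$ if and only if it is admissible and satisfies a congruence at each smooth point with non-cyclic stabiliser. It is a limit of smooth curves of characteristic $p$ if and only if it is admissible and satisfies an explicit inequality at certain nodes. The last section shows that the result fails if either hypothesis is dropped.

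Wild actions on nodes were studied by Henrio \cite{He}, who smoothed certain nodes with cyclic or dihedral stabiliser of order divisible only by a low power of $p$, and infinitesimally by Bertin and Maugeais \cite{Be-Ma}. For a curve without nodes our question in characteristic $0$ is the local lifting problem, and our answer is the one conjectured by Obus \cite[Conjecture 1.9]{Ob}. It was known for cyclic groups (the Oort conjecture, \cite{Ob-We}, \cite{Po}), for Sylow subgroups of order $p$ \cite{BWZ}, in special cases treated in \cite{Ob}, and very recently for dihedral groups (\cite{Ka-Ra}, \cite{Ha}). To my knowledge it was open in general. We use none of these lifting theorems, so we also obtain a new proof of them.

The method is to replace covers by differential forms. In characteristic $0$ we do this by moving the branch points to the tilt of the ground field. Each step in a cyclic tower then becomes an exact equation $\cC\eta=\lambda\eta+\beta$ over a valuation ring of characteristic $p$, where $\cC$ is the Cartier operator, and this equation is solved by counting dimensions. Equations of this shape occur over the residue field, as leading terms, in \cite{Ob-We} and \cite{Ob}. The use of flatness in place of an invertible Jacobian is found in \cite{Ka-Ra} and \cite{Ha}. Our passage from forms to Kummer covers adapts the construction of primary units by Hasse and Vostokov \cite{Vo}. Towers over a disc in equal characteristic were treated by other means in \cite{Da}.

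\section{Preliminaries}

We fix an algebraically closed field $k$ of characteristic $p>0$. A curve over $k$ is connected and projective, with at most nodes as singularities. An action on it is \emph{generically free} if it is free on a dense open set. By $R$ we denote a complete discrete valuation ring with residue field $k$, which may always be replaced by a finite extension.

\begin{definition}
A \emph{smoothing} of an action of $G$ on a curve $C$ is a flat projective curve with $G$-action over some $R$, with special fibre $(C,G)$ and smooth generic fibre. A smoothing of an action on $k[[x]]$, resp.\ $k[[x,y]]/(xy)$, is a lifting to $R[[x]]$, resp.\ to $R[[x,y]]/(xy-\pi)$ with $\pi\ne0$. The \emph{characteristic} of a smoothing is that of $R$.
\end{definition}

We use the local-global principle (\cite{Be-Me}, \cite{He}): \emph{a generically free action has a smoothing of a given characteristic if and only if, for each point $c$, the action of the stabiliser $G_c$ on $\hat\cO_{C,c}$ has one.} We also recall that a local smoothing may be divided by a normal subgroup which preserves the branches and acts faithfully on them. The norms of $x$ and $y$ are coordinates on the quotient, which is a smoothing of the quotient action.

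Write $\phi$ for Frobenius. For an $\F_p$-algebra $S$ we have $H^1(S,\Z/p^n)=W_n(S)/(\phi-1)$. The image of a class $\chi$ in $H^1(S,\Z/p^i)$ is denoted $\chi_i$. Over $k((z))$, say that $(f_1,\dots,f_n)$ has \emph{weight} $\le m$ if each $f_l$ has a pole of order at most $m/p^{n-l}$. These vectors form a group, and their classes have conductor at most $m+1$. Each class has a unique \emph{standard} representative, in which the $f_l$ are polynomials in $z^{-1}$ with exponents prime to $p$. In particular it extends uniquely to $k[z^{-1}]$. If $\chi_i\neq0$, its conductor is $u_i+1$, where $u_i=\max_{l\le i}p^{i-l}\deg f_l$ for the standard representative (\cite{Br}, \cite{Ga}). Each class can also be written uniquely as a finite sum
\begin{equation}\label{KW}
\sum_{j>0,\ p\nmid j}c_j[z]^{-j},\quad c_j\in W_n(k),\qquad\text{and then}\quad
u_i=\max\{\,jp^{\,i-1-v_p(c_j)}:v_p(c_j)<i\,\}
\end{equation}
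(see \cite{Ko-Wa}).

The Cartier operator sends $az^j\,dz/z$ to $a^{1/p}z^{j/p}\,dz/z$ if $p\mid j$ and to $0$ otherwise. Its kernel consists of the exact forms. A rational form on $\PP^1$ fixed by $\cC$ has only simple poles, with residues in $\F_p$. Serre's map \cite{Se}
\[
D_n(f_1,\dots,f_n)=\sum_l f_l^{\,p^{n-l}-1}df_l
\]
is additive on $W_n(k((z)))$, its kernel is the image of $\phi$, and $\cC D_n(f_1,\dots,f_n)=D_{n-1}(f_1,\dots,f_{n-1})$. All of this holds over any algebraically closed field of characteristic $p$.

\begin{lemma}\label{flat}
Let $\cO$ be a valuation ring with residue field $k$ and algebraically closed fraction field. Let $Z\subset\mathbf A^{r+d}_{\cO}$ be defined by $r$ equations. If $Z_k$ has dimension at most $d$ at a $k$-point, that point lifts to $Z(\cO)$.
\end{lemma}
\begin{proof}
After adding $d$ linear equations we may assume that $d=0$. Near the point, $Z$ is then a quasi-finite relative complete intersection, hence flat. As $\cO$ is henselian, the local ring of $Z$ at the point is finite and flat over $\cO$. It therefore has a point with values in the fraction field, and this point is integral.
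\end{proof}

\section{Group quotients at wild points}

In this section $G$ is the stabiliser of a point under a generically free action, and $B_0$ is the complete local ring at that point. Let $H\subset G$ be the subgroup preserving each branch. It acts faithfully on each of them, so $H=P\rtimes\mu_N$ with $P$ a $p$-group and $p\nmid N$. If $P\ne1$, the \emph{jump} of a branch with parameter $x$ is
\[
u=\min_{\sigma\in P}\operatorname{ord}_x(\sigma(x)/x-1).
\]
We write $\res u$ for the integer in $[1,N]$ congruent to $u$ modulo $N$.

\begin{definition}
The action is \emph{admissible} at a node if its stabiliser acts trivially on the tensor product of the tangent lines of the two branches.
\end{definition}

For groups of order prime to $p$ this agrees with the notion of \cite{Ek}. An automorphism of $R[[x,y]]/(xy-\pi)$, $\pi\neq0$, permutes the divisors of $x$ and $y$. So it sends $(x,y)$ to $(vx,v^{-1}y)$ or $(vy,v^{-1}x)$ for a unit $v$. Hence \emph{an action which has a smoothing is admissible}.

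For the rest of the section we assume that the action is admissible, if the point is a node, and that $G$ has a non-trivial cyclic Sylow $p$-subgroup. We call the action \emph{exceptional} if $p=2$ and $G\ne H$. In that case $H=P\times\mu_N$, so $\mu_N$ is normal in $G$, and $G/\mu_N$ is a cyclic $2$-group.

\begin{lemma}\label{exc}
An exceptional action has a smoothing of a given characteristic if and only if the action of $G/\mu_N$ on $B_0^{\mu_N}$ has one.
\end{lemma}
\begin{proof}
Only sufficiency needs proof. Write the smoothing of the quotient as $R[[X,Y]]/(XY-\pi^N)$ and embed it in $R[[x,y]]/(xy-\pi)$ by $X=x^N$, $Y=y^N$. Units have $N$'th roots, so each automorphism of the first ring extends in $N$ ways to the second. The extensions reduce to its $N$ admissible extensions to $B_0$. Thus the extensions of the elements of $G/\mu_N$ form a group which reduces isomorphically to $G$.
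\end{proof}

In the exceptional case we therefore assume $N=1$, and put $\Pi=G$. Otherwise we put $\Pi=P$. In either case $\Pi\cong\Z/p^n$, and $\Gamma=G/\Pi$ has order prime to $p$, so that its action on $B_0^\Pi$ can be linearised. There are two possibilities.
\begin{itemize}
\item The \emph{disc case}: $B_0^\Pi=k[[z]]$, and $\Gamma=\mu_N$ acts by $z\mapsto\zeta z$. This occurs at smooth points and at exceptional nodes.
\item The \emph{annulus case}: $B_0^\Pi=k[[z,w]]/(zw)$. Either $\Gamma=\mu_N$, acting by $(z,w)\mapsto(\zeta z,\zeta^{-1}w)$, or $p$ is odd and $\Gamma$ is the dihedral group generated by $\mu_N$ and the reflection $z\leftrightarrow w$. We let $\varepsilon\colon\Gamma\to\{\pm1\}$ be the character with kernel $\mu_N$.
\end{itemize}
Statements about $w$ and about primed quantities are to be ignored in the disc case.

On each branch of the quotient we have a class in $H^1(-,\Z/p^n)$. We denote this class, or pair of classes, by $\bar\chi$, and the associated integers by $u_i$ and $u_i'$. There is a character $\psi\colon\Gamma\to\F_p^\times$ with $\gamma^*\bar\chi=[\psi(\gamma)]\bar\chi$; up to inversion it is the action of $\Gamma$ on $\Pi$ by conjugation. If the action is not exceptional, $u_1$ and $u_1'$ are the jumps. By uniqueness of the normal forms, a power $z^{-j}$ can occur in them only if $\zeta^{-j}=\psi(\zeta)$ on $\mu_N$. Hence
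\[
j\equiv u_i\equiv pu_i\equiv-u_i'\pmod N .
\]
If the action is exceptional then $\bar\chi_1=0$, the jump is $u_2$ (when $n\ge2$), and we put $u_1=1$ by convention.

Let $K$ be the fraction field of $R$. In the annulus case let $T\ne0$ lie in the maximal ideal of $R$ and put $w=T/z$. Then $\Gamma$ acts on $\PP^1_K$ by the same formulas. We say that $\chi\in H^1(\bar K(z),\Z/p^n)$ \emph{reduces to} $\bar\chi$ if, over the completion of $\bar K$, its restrictions to the closed discs $|z|\ge1$ and $|w|\ge1$ are the generic fibres of the finite \'etale covers which lift the covers of $k[z^{-1}]$ and $k[w^{-1}]$ given by $\bar\chi$.

\begin{proposition}\label{cover}
Suppose that $\chi$ has order $p^n$, reduces to $\bar\chi$, and satisfies $\gamma^*\chi=[\psi(\gamma)]\chi$ for $\gamma\in\Gamma$. Suppose that the degree $d_i$ of the conductor of each $\chi_i$ is at most $u_i+1$ in the disc case and at most $u_i+u_i'$ in the annulus case. Then the action of $G$ on $B_0$ has a smoothing over a finite extension of $R$.
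\end{proposition}
\begin{proof}
Let $\mathcal X$ be $\PP^1_R$, resp.\ the curve $zw=T$ in $\PP^1_R\times\PP^1_R$, and let $\mathcal Y$ be its normalisation in the cover given by $\chi$. After enlarging $R$, the special fibre $Y_0$ is reduced and $\mathcal Y$ commutes with further extension of scalars. The curve $Y_0$ is connected, and away from the origin it is the \'etale cover given by $\bar\chi$. Let $\delta$ be the colength of $\cO_{Y_0}$ in its normalisation. We apply the Hurwitz and conductor-discriminant formulas to the generic fibre and to the normalisation of $Y_0$. In the annulus case this gives
\[
2\delta=2p^n+\sum_{i=1}^n(p^i-p^{i-1})(d_i-u_i-u_i'-2)\le2 .
\]
In the disc case it gives $2\delta\le0$, or $2\delta\le d_1\le2$ if the action is exceptional. When $B_0$ is a node, the normalisation of $Y_0$ has two components, each with one point over the origin, so these points are joined in a node. In all cases the complete local ring of $\mathcal Y$ over the origin is thus a smoothing of the action of $\Pi$ on $B_0$.

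The automorphisms of $\mathcal Y$ covering elements of $\Gamma$ form an extension $G'$ of $\Gamma$ by $\Pi$, which acts on $B_0$. In the disc case $G'=G$. In the annulus case both groups lie in the group of all automorphisms of $B_0$ covering elements of $\Gamma$, which is an extension of $\Gamma$ by $\Pi\times\Pi$. By the Schur--Zassenhaus theorem, complements to $\Pi$ in $G$ and in $G'$ are conjugate under $\Pi\times\Pi$. Hence so are $G$ and $G'$.
\end{proof}

\section{Deformation of differential forms}

We keep $\Gamma$ and $\psi$. Let $\cO\supset k$ be a rank one valuation ring with maximal ideal $\m$, residue field $k$ and algebraically closed fraction field $L$. Fix $\lambda\in\m$, possibly zero. A bar denotes reduction modulo $\m$. In the disc case put $\Lambda=\cO[z]$ and $\Delta=dz$. In the annulus case put
\[
\Lambda=\cO[z,w]/(zw-T),\qquad\Delta=dz/z=-dw/w,
\]
with $T\in\m$. Coefficients and degrees refer to the basis $1,z^j,w^j$ ($j>0$).

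A \emph{$\psi$-form} is a form $\eta$ with $\gamma^*\eta=\psi(\gamma)\eta$ for all $\gamma\in\Gamma$. A \emph{special form} is a $\psi$-form on the special fibre which is a finite sum $\sum_{j>0}\eta_jz^{-j}dz/z$ on the $z$-branch, and likewise on the $w$-branch. Its \emph{order} on a branch is the largest $j$ that occurs.

\begin{definition}
A \emph{denominator} of order $u$, resp.\ $(u,u')$, is an element of $\Lambda$ of the shape
\[
Q=z^{u+1}+(\text{lower terms}),\qquad\text{resp.}\qquad Q=z^u+(\text{lower terms})+cw^{u'},\quad c\in\cO^\times,
\]
such that $\Delta/Q$ is a $\psi$-form. It is \emph{centred} if the lower terms have coefficients in $\m$. We let $\Omega(Q)$ be the module of forms $g\Delta/Q$ with $g\in\Lambda^\Gamma$ of degree $<u$ in $z$ and $<u'$ in $w$.
\end{definition}

When $\psi=\varepsilon$ we count $Q=1$ as a centred denominator of order $(0,0)$. We will use two observations.

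(a) Let $Q$ be centred and $T\neq0$. Then $Q$ has $u+1$ roots in $|z|<1$, resp.\ $u+u'$ roots in $|T|<|z|<1$. The space $\Omega(Q)\otimes L$ consists of the $\psi$-forms on $\PP^1_L$ with poles bounded by these roots. Such a form lies in $\Omega(Q)$ if and only if it is \emph{integral}, meaning that its expansions in $z^{-1}$ and in $w^{-1}$ have coefficients in $\cO$. This is seen by multiplying or dividing the expansions by $Q$.

(b) We have $\cC(g\Delta/Q)=\cC(gQ^{p-1}\Delta)/Q$. So $\cC$ preserves $\Omega(Q)$, and the $p$'th powers of the coefficients of the new numerator are polynomials in $T$ and the coefficients of $g$ and $Q$. An equation $\cC\eta=\lambda\eta+\beta$ in $\Omega(Q)$ therefore amounts to as many polynomial equations as $g$ has free coefficients.

The essential point is the following count on one branch. It is close to the count of Artin--Schreier curves in \cite{Pr-Zh}.

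\begin{lemma}\label{count}
Let $u$ be an integer with $pu\equiv u\pmod N$. If $u>0$ let $\bar\beta$ be a form on the $z$-line over $k$ with a pole of order $u+1$ at $0$, and otherwise let $\bar\beta=0$. For $m\ge0$ let $S_m$ be the variety of pairs $q,g\in k[z^N]$, with $q$ monic of degree $Nm$, such that $\eta=g\,dz/(z^{u+1}q)$ is regular at $\infty$ and $\cC\eta=\bar\beta$. Then $\dim S_m\le m$.
\end{lemma}
\begin{proof}
Consider the $r$-dimensional family of $q=z^{Nm_0}\prod_{l=1}^r(z^N-b_l)^{m_l}$ with the $b_l$ distinct and non-zero, and put $U=u+Nm_0$. If $u>0$ and a solution $\eta$ exists, then $z^{-pu}dz/z$ occurs in its expansion at $0$, so that $U\ge pu$.

Two solutions with the same $q$ differ by an exact form, which is determined by its polar parts at $0$ and at one point of each orbit $z^N=b_l$. It has no residues, so the $l$'th orbit contributes at most $m_l-1$ parameters. At $0$ it involves only those $z^{-j}dz/z$ for which $j$ is prime to $p$ and lies in
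\[
J=\{j: 0<j\le U,\ j\equiv u\bmod N\}.
\]
At most $m_0$ elements of $J$ exceed $u$, and multiplication by $p$ maps the others injectively into $J$. So at most $m_0$ elements of $J$ are prime to $p$. Altogether we get at most $r+m_0+\sum(m_l-1)=m$ parameters.
\end{proof}

\begin{proposition}\label{step}
Let $Q$ be a centred denominator of order $(u,u')$ and let $\beta\in\Omega(Q)$. Assume either that $\bar\beta$ has order exactly $(u,u')$, or that $u,u'\le0$ and $\beta=0$. Let $\bar\eta$ be a special form of order $(v,v')$, with $v>u$, $v'>u'$ and $\cC\bar\eta=\bar\beta$. Then there are a centred denominator $Qq$ of order $(v,v')$, with $q\in\Lambda^\Gamma$, and a lifting $\eta\in\Omega(Qq)$ of $\bar\eta$ such that
\[
\cC\eta=\lambda\eta+\beta .
\]
\end{proposition}
\begin{proof}
As $\bar\eta$ and $\Delta/\bar Q$ are $\psi$-forms, $v=u+Nm$ and $v'=u'+Nm'$ with integers $m,m'$. We take as unknowns the coefficients of the numerator $g$ of $\eta$ and of an invariant $q=z^{Nm}+\cdots$, resp.\ $q=z^{Nm}+\dots+cw^{Nm'}$. The number $d$ of free coefficients of $q$ is $m$ in the disc case and in the dihedral case, where $c=1$. It is $m+m'$ in the remaining case. By (b), the equation defines a scheme $Z$ with $d$ more unknowns than equations.

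The form $\bar\eta$ gives a $k$-point of $Z$ with $\bar q=z^{Nm}$, resp.\ $z^{Nm}+cw^{Nm'}$. Here $c\ne0$ is chosen so that the numerators on the two branches have the same constant term; in the dihedral case $c=1$ does this, by symmetry. By Lemma \ref{flat} it is enough to show that $\dim Z_k\le d$ where $c\neq0$.

In the disc case and the dihedral case, restriction to the $z$-branch embeds $Z_k$ in $S_m$. In the remaining case we restrict to both branches, and rescale to make the denominator on the $w$-branch monic. This gives a map to $S_m\times S_{m'}$, and a point is determined by its image and by $c$. If $q$ or $g$ has a non-zero constant term, then $c$ is determined by the image, on comparing that term on the two branches. If neither has, then on the $z$-branch both are divisible by $z^N$, so the image lies in a copy of $S_{m-1}\times S_{m'}$. Both loci have dimension at most $m+m'$.
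\end{proof}

This will carry us up a tower. To begin one we also need some explicit exact forms.

\begin{lemma}\label{exact}
Let $a<j<b$ be integers congruent modulo $N$, with $p\mid j$ and $p\nmid ab$. There is an $h=z^b+\dots+cz^a\in z^ak[z^N]$, with $c\neq0$, such that $dz/(zh)$ is exact.
\end{lemma}
\begin{proof}
Write $b=a+Nd$ and $j=a+Ni$. We may take $0<i<p$. We need a polynomial $F(s)$ of degree $d$, with $F(0)\ne0$, such that the series $1/F$ has no exponent congruent to $-i$ modulo $p$. Let $e\in[1,p]$ be congruent to $d$ modulo $p$; then $e\ne i$ as $p\nmid b$.

If $e>i$, take $F=(1-s)^d$, so that $1/F$ is $(1-s)^{p-e}$ times a $p$'th power. If $e<i$ then $d>p$, and we take $F=(1-s)^{d-p+1}(1-\alpha s)^{p-1}$. Now $1/F$ is $(1-s)^{p-1-e}(1-\alpha s)$ times a $p$'th power, and the condition is
\[
\binom{p-1-e}{p-i}+\alpha\binom{p-1-e}{p-i-1}=0 .
\]
Both binomial coefficients are non-zero in $k$, so this has a solution $\alpha\ne0$.
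\end{proof}

\begin{proposition}\label{first}
Let $\bar\eta$ be an exact special form of order $(u,u')$, non-zero on each branch. Suppose that one of the following holds.
\begin{enumerate}
\item[i)] We are in the disc case with $u\equiv0$ or $-1\pmod N$, or in the annulus case with $\psi=\varepsilon$.
\item[ii)] We are in the annulus case and $\lambda\ne0$.
\item[iii)] We are in the annulus case, $\lambda=0$, the form $\bar\eta$ is a monomial on each branch, and $u>p\res u$ or $u'>p\res{u'}$.
\end{enumerate}
Then, for a suitable $T\ne0$, there are a centred denominator $Q$ of order $(u,u')$ and a lifting $\eta\in\Omega(Q)$ of $\bar\eta$ with $\cC\eta=\lambda\eta$.
\end{proposition}
\begin{proof}
In case i) one of $z$ and $1$ is a denominator of order $\le0$, and we apply Proposition \ref{step} with $\beta=0$ and any $T\neq0$. So assume that we are in the annulus case and $\psi\ne\varepsilon$.

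Suppose that $\Gamma=\mu_N$ and $\lambda\ne0$. Put $m=\lceil u/N\rceil$ and $m'=\lceil u'/N\rceil$. As $\psi\ne1$, a denominator has no constant term, and each of $Q$ and $g$ has $m+m'-1$ free coefficients. We take these coefficients \emph{and} $T$ as unknowns. Then $\bar\eta$ gives a solution over $k$ with $T=0$, with $Q=z^u+cw^{u'}$, and with $g$ having non-zero constant term. We claim that the solutions over $k$ near it form a set of dimension at most $m+m'$.

Those with $T=0$ embed in $S_m\times S_{m'}$ as in the last proof, where Lemma \ref{count} is applied to the negative integers $u-Nm$ and $u'-Nm'$. Now fix $T\in k^\times$. The $Q$ with $r$ distinct orbits of roots form a set of dimension $r$. For each root $x$, the form $\sum_\gamma\psi(\gamma)^{-1}\gamma^*(dz/(z-x))$ lies in $\Omega(Q)$ and has non-zero residues exactly on the orbit of $x$. Exactness thus imposes at least $r$ independent conditions on $g$. This leaves at most $m+m'-1$ parameters for each $T$, and proves the claim.

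Lemma \ref{flat} now gives a solution over $\cO$. If it had $T=0$, then $\eta$ would have a multiple pole at the origin of the $z$-branch. This is impossible when $\cC\eta=\lambda\eta$ with $\lambda\ne0$.

Suppose that $\Gamma=\mu_N$ and iii) holds. Take $h$ from Lemma \ref{exact}, with $a=-u'$, $b=u$, and $j=p\res u$ or $-p\res{u'}$. Choose $s\in\m\setminus0$ and $c_1\in k^\times$, and let $T^{u'}=c_1s^{u+u'}$. Then $Q=s^uh(z/s)$ is a centred denominator, since its coefficient of $w^l$ is a constant multiple of $s^{u+l}/T^l$. The form $\Delta/Q$ is exact, and for suitable $c_1$ a constant multiple of it lifts $\bar\eta$.

Suppose finally that $\Gamma$ is dihedral. It is generated by reflections, so $\ker\psi$ has index $N_1\le2$ and contains a reflection, which we may take to be $z\leftrightarrow w$. Put $N_0=N/N_1$ and $X=z^{N_0}+w^{N_0}$. Then $\bar\eta$ comes from an exact special form of order $b=u/N_0$ on the $X$-line, on which $\mu_{N_1}$ acts, and $b$ is odd if $N_1=2$.

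This form lifts to a solution $g\,dX/Q_1$ of $\cC\eta=\lambda\eta$ for which the centred denominator $Q_1$ has two distinct roots. If $\lambda\neq0$ this follows from i), since all $b+1$ roots are then simple. Under iii) we have $b>p$, and we rescale the form of Lemma \ref{exact} for $(p-N_1,p,b)$ and the modulus $N_1$. After a translation if $N_1=1$, the two roots may be taken to be opposite. So $Q_1=(X^2-4T^{N_0})Q_2$ for some $T\in\m\setminus0$. For this $T$ the pull-back of the form is
\[
\frac{N_0\,g(X)\,\Delta}{(z^{N_0}-w^{N_0})\,Q_2(X)},
\]
whose denominator is centred of order $(u,u)$.
\end{proof}

\section{From differential forms to covers}

We return to the local action of Section 1, and begin with equal characteristic.

\begin{proposition}\label{charp}
The action at a node has a smoothing of characteristic $p$ in each of the following cases.
\begin{enumerate}
\item[i)] It is not exceptional, and $\psi=\varepsilon$ or $u_1>p\res{u_1}$ or $u_1'>p\res{u_1'}$.
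\item[ii)] It is exceptional, and $n=1$ or $u_2>2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $L$ be an algebraic closure of $k((t))$, and let $(f_1,\dots,f_n)$ be the standard representative of $\bar\chi$ on each branch. In case ii) we have $f_1=0$ and $u_i\ge2^{i-1}$, so the class of $(t/z,f_2,\dots,f_n)$ satisfies Proposition \ref{cover}.

In case i), extracting a root of a unit in $k[[z^N]]$ and in $k[[w^N]]$, we may choose the coordinates so that $f_1$ is a monomial on each branch. The special forms $\bar\eta_i=D_i(f_1,\dots,f_i)$ have order $(u_i,u_i')$, and $\cC\bar\eta_i=\bar\eta_{i-1}$. By Propositions \ref{first} and \ref{step} with $\lambda=0$, they lift to $\eta_i\in\Omega(Q_i)$ with $\cC\eta_1=0$ and $\cC\eta_i=\eta_{i-1}$, where $Q_i$ is centred of order $(u_i,u_i')$.

An exact form $h\,dz/z$ has a unique primitive in $\bigoplus_{l=1}^{p-1}z^lL(z^p)$, namely $(z\,d/dz)^{p-2}h$. Taking this primitive commutes with $\Gamma$, and is termwise integration on the expansions in $z^{-1}$ and $w^{-1}$. Use it to define $F_1,\dots,F_n\in L(z)$ successively by $D_i(F_1,\dots,F_i)=\eta_i$; the relations $\cC\eta_i=\eta_{i-1}$ show that the form to be integrated is exact at each stage. The $F_i$ are then integral on both closed discs, reduce to the $f_i$, and satisfy $\gamma^*F_i=\psi(\gamma)F_i$. So the class $\chi$ of $(F_1,\dots,F_n)$ reduces to $\bar\chi$ and transforms by $[\psi]$.

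It remains to bound the conductors at $x\in L^\times$. Let $m_i+1$ be the order of the pole of $\eta_i$ at $x$, with $m_i=0$ if there is none. The $\eta_i$ have no residues, and $m_i\ge pm_{i-1}$. We claim that $F_i$ has a pole of order at most $pm_i$. By induction, $dF_i$ has a pole of order at most $pm_i+1$, and hence of order at most $pm_i$ because it is exact. The claim follows since $z\,d/dz$ is linear over $L(z^p)$. In particular $\chi_i$ is unramified where $\eta_i$ is regular.

Now solve the same equations by termwise integration in $L((z-x))$. This gives a vector $F'$ of length $i$ and weight $\le m_i$ with $D_iF'=\eta_i$. Thus $(F_1,\dots,F_i)-F'=\phi(F'')$ for some $F''$. The left side has weight $\le pm_i$, so $F''$ has weight $\le m_i$. At $x$ the class $\chi_i$ is represented by $F'+F''$, and so has conductor at most $m_i+1$. Summing over the roots of $Q_i$ gives $d_i\le u_i+u_i'$, and Proposition \ref{cover} applies.
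\end{proof}

For characteristic $0$, let $K$ be the completed algebraic closure of the fraction field of $W(k)$, with $v(p)=1$, and let $L\supset\cO$ be its tilt (\cite[\S3]{Sc}). We need the following standard facts. The field $L$ is complete and algebraically closed of characteristic $p$. There is a multiplicative surjection $x\mapsto x^\sharp$ from $L$ to $K$, which preserves absolute values and identifies the residue fields. There is a continuous ring homomorphism, Fontaine's map $\theta\colon W(\cO)\to\cO_K$, with $\theta[x]=x^\sharp$.

Let $E(Y)=\exp(\sum Y^{p^r}/p^r)$ be the Artin--Hasse series. Choose $\tau\in\m$ such that $\zeta=E(\tau^\sharp)$ is a primitive $p^n$'th root of unity, and use $\zeta$ to identify $\mu_{p^n}$ with $\Z/p^n$. Put
\[
t=E(\tau)^{p^n}-1\in\m\setminus0,\qquad\kappa=[1+t]-1\in W(\cO),\qquad\lambda=t^{(p-1)/p}.
\]
Then $\kappa$ is invertible in $W(L)$. The element $\xi=\phi(\kappa)/\kappa=\sum_{l<p}[1+t]^l$ lies in $W(\cO)$. It reduces to $\lambda^p$ modulo $p$, and to $p$ in $W(k)$.

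\begin{lemma}\label{kummer}
Let $a_x$ be integers indexed by a finite subset of $\m$. Suppose that for each $j>0$ prime to $p$ we have
\[
\sum_xa_x[x]^j\equiv-j\kappa c_j\pmod{p^n}\qquad\text{with }c_j\in W(\cO).
\]
Then the Kummer cover $Y^{p^n}=\prod(1-x^\sharp X)^{a_x}$ of the disc $|X|\le1$ is the generic fibre of a finite \'etale cover of $A=\cO_K\langle X\rangle$, whose reduction has class $\sum\bar c_j[X]^j\in W_n(k[X])$.
\end{lemma}
\begin{proof}
For large $j$ we have $\bar c_j=0$ in $W_n(k)$. In the product
\[
1-x^\sharp X=\prod_{p\nmid j}E\bigl((x^\sharp X)^j\bigr)^{-1/j},
\]
the factors with $j$ large are so close to $1$ that their product is a $p^n$'th power in $A^\times$. We discard these $j$, and sum over the others to form the polynomials
\[
f=\sum c_jX^j,\qquad b=-\sum_jj^{-1}\sum_xa_x[x]^jX^j .
\]
Thus $b\equiv\kappa f\pmod{p^n}$.

Let $\mathcal A$ be the $p$-adic completion of $W(\cO)[X]$, with $\phi(X)=X^p$, and extend $\theta$ to $\mathcal A\to A$. On the \'etale site of $\mathcal A/p^m$ the map $\phi-1$ is surjective with kernel $\Z/p^m$, by d\'evissage to the Artin--Schreier sequence. So the equations $\phi\nu-\nu\equiv f\pmod{p^m}$ define a tower of \'etale $\Z/p^m$-torsors over $\mathcal A$. Let $B_m$ be their base changes by $\theta$. The map $\mathcal A\to W(k[X])$, $X\mapsto[X]$, commutes with $\phi$, so the reduction of $B_n$ has class $\sum\bar c_j[X]^j$. Let $\mathcal B$ and $B$ be the $p$-adically completed unions of the two towers. Then $\mathcal B$ contains $\nu$ with $\phi\nu-\nu=f$, and the generator $\sigma$ of $\Z_p$ acts by $\sigma\nu=\nu+1$.

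Choose $\varpi\in\m$ dividing $\tau$ and all the $x$. There is a ring homomorphism $\mathcal B\to W(B)$ with ghost components $\theta\phi^r$. For $a\in[\varpi]\mathcal B$, the coordinates $a_0,a_1,\dots$ of its image satisfy $a_r\in(\varpi^\sharp)^{p^r}B$. So $\cE(a)=\prod E(a_r)$ converges, and defines a homomorphism $[\varpi]\mathcal B\to B^\times$ with
\[
\log\cE(a)=\sum_{r\ge0}p^{-r}\theta\phi^r(a).
\]
It maps $[\varpi]\mathcal A$ into $A^\times$, and our truncated product is $\cE(b)$.

Put $y=\cE([\tau]\phi\nu)$. Then $\sigma y=\cE([\tau])y=\zeta y$. Hence $y\in B_n^\times$, and $B_n[1/p]$ is the Kummer cover attached to $y^{p^n}\in A^\times$. It remains to compare $y^{p^n}$ with $\cE(b)$.

Write $\tau_0=\tau^\sharp$ and $\ell_r=\log E(\tau_0^{p^r})$. As $\ell_0=0$,
\[
\ell_r=\sum_{i\ge r}p^{r-i}\tau_0^{p^i}=-\sum_{i<r}p^{r-i}\tau_0^{p^i}.
\]
The second expression gives $v(\ell_r)>1$. Since $v(\tau_0)>p^{-n}$, the first gives $v(\ell_r)\ge r-n+1$ for $r>n$. The identity $E(Y)^p=\exp(pY)E(Y^p)$ gives $E(\tau_0^{p^r})=\zeta^{p^r}\exp\ell_r$. From $\phi^{r+1}\nu=\nu+f+\dots+\phi^rf$ and $\ell_0=0$ we get
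\[
\log y=\sum_rp^{-r}\ell_r\,\theta\phi^r(f).
\]

Let $s=E([\tau])^{p^n}-1\in[\tau]W(\cO)$. Then $\theta\phi^r(s)=\exp(p^n\ell_r)-1$, so that
\[
\log\cE(sf)=p^n(\log y+M),\qquad M=\sum_rp^{-n-r}\bigl(\exp(p^n\ell_r)-1-p^n\ell_r\bigr)\theta\phi^r(f).
\]
The $r$'th coefficient in $M$ has valuation at least $n-r+2v(\ell_r)-1$. This exceeds $1$ and tends to infinity, so $\exp M\in A^\times$. Thus $\cE(sf)$ is a constant times $(y\exp M)^{p^n}$.

Finally, $E([\tau])\equiv[E(\tau)]\pmod p$ gives $s\equiv\kappa\pmod{p^n}$. So $b-sf$ is divisible by $p^n$ and by $[\varpi]$, and hence by their product. It follows that $\cE(b)/\cE(sf)$ is a $p^n$'th power in $A^\times$.
\end{proof}

\begin{proposition}\label{char0}
The action has a smoothing of characteristic $0$ if the point is a node, or if it is a smooth point with $u_1\equiv0$ or $-1\pmod N$.
\end{proposition}
\begin{proof}
We denote by $\omega_j$ the coefficient of $z^{-j}dz/z$ in the expansion of a form $\omega$ in $z^{-1}$. All that is said about these coefficients applies equally to the expansion in $w^{-1}$, where $zw=[T]$ over Witt rings. Write $\bar\chi=\sum\bar c_j[z]^{-j}$ as in \eqref{KW}, and define a form over $W_n(k)$ on each branch by
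\[
\bar\omega=\sum_{p\nmid j}\ \sum_{r<n}d\bigl(\phi^r(\bar c_j)z^{-jp^r}\bigr).
\]
It transforms by $[\psi]$ and satisfies $\bar\omega_{pj}=p\phi(\bar\omega_j)$. Modulo $p^i$ it has order exactly $(u_i,u_i')$, provided that $\bar\chi_i\ne0$.

We prove the following by induction on $i\le n$. \emph{There are a centred denominator $Q_i$ of order $(u_i,u_i')$ and a $[\psi]$-form over $W(L)$}
\begin{equation}\label{omega}
\omega=\kappa^{-1}\sum_xa_x\frac{dz}{z-[x]},\qquad a_x\in\Z_p,\quad\sum a_x=0,
\end{equation}
\emph{with $x$ running through the roots of $Q_i$, such that $\omega$ modulo $p^i$ is integral and reduces to $\bar\omega$.} The step from $i-1$ to $i$ will change the $a_x$ only by multiples of $p^{i-1}$. Note that $\omega_j=\kappa^{-1}\sum a_x[x]^j$, so every form \eqref{omega} satisfies
\begin{equation}\label{frob}
\omega_{pj}=\xi\,\phi(\omega_j).
\end{equation}

Assume first that the action is not exceptional. If $\eta\in\Omega(Q)\otimes L$ satisfies $\cC\eta=\lambda\eta$, then $t\eta$ is fixed by $\cC$. So $\eta$ is the reduction modulo $p$ of a $[\psi]$-form \eqref{omega}: lift the residues of $t\eta$ with sum zero, and average over $\Gamma$. The case $i=1$ thus follows from Proposition \ref{first}, applied to $\bar\omega$ modulo $p$.

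Let $Q=Q_{i-1}$ and $\omega$ be given, and write $(u,u')$ for the order of $Q$. Let $\tilde Q$ be $\prod(z-[x])$, resp.\ $z^{-u'}\prod(z-[x])$, the product being over the roots of $Q$ with multiplicity. This is a centred denominator over $W(\cO)$, with $W(\m)$ in place of $\m$. Indeed, in the annulus case the product of all the roots has absolute value $|T|^{u'}$ and each root has absolute value $>|T|$, so a product of $u+l$ roots lies in $T^l\m$ for $0\le l<u'$. As in (a), the numerator $\omega\tilde Q/\Delta$ has integral coefficients modulo $p^{i-1}$. Lifting them, we may write
\[
\omega\equiv\alpha+p^{i-1}\eta^0\pmod{p^i},
\]
with $\alpha\in\Omega(\tilde Q)$ integral and $\eta^0\in\Omega(Q)\otimes L$. Put $\beta=\cC\eta^0-\lambda\eta^0$. By \eqref{frob},
\begin{equation}\label{beta}
p^{i-1}\beta_j^p\equiv\xi\phi(\alpha_j)-\alpha_{pj}\pmod{p^i}.
\end{equation}
So $\beta$ is integral, even if $\eta^0$ is not, and $\beta\in\Omega(Q)$.

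Define a special form $\bar\eta$ by $\bar\omega\equiv\bar\alpha+p^{i-1}\bar\eta\pmod{p^i}$. Comparing $\bar\omega_{pj}=p\phi(\bar\omega_j)$ with the reduction of \eqref{beta} gives $\cC\bar\eta=\bar\beta$. Since $\tilde Q$ is centred, $\bar\alpha$ has order at most $(u,u')$. Therefore $\bar\eta$ has order $(u_i,u_i')$, and
\[
p^{i-1}\bar\eta_{pu}\equiv p\phi(\bar\omega_u)\not\equiv0\pmod{p^i}.
\]
So $\bar\beta$ has order exactly $(u,u')$. Proposition \ref{step} now gives $Q_i=Qq$ and a lifting $\eta\in\Omega(Q_i)$ of $\bar\eta$ with $\cC(\eta-\eta^0)=\lambda(\eta-\eta^0)$. Add to $\omega$ the product of $p^{i-1}$ and a form \eqref{omega} which lifts $\eta-\eta^0$. The result is congruent to $\alpha+p^{i-1}\eta$ modulo $p^i$, and this completes the step.

If the action is exceptional, only the steps $i=1,2$ need to be changed. For $i=1$ take $c\in\m\setminus0$, $Q_1=z(z-ct)$, $a_{ct}=1$ and $a_0=-1$. Since $\kappa\equiv[t]+2[t^{1/2}]\pmod4$, in the step to $i=2$ we may take
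\[
\alpha=[c]\,dz/\tilde Q_1,\qquad\eta^0=ct^{-1/2}dz/Q_1,\qquad\beta=(1+t^{1/4})\,c\,dz/Q_1 .
\]
We have to lift $\bar\eta$ to a solution $\eta=g\,dz/(Q_1q)$ of $\cC\eta=\lambda\eta+\beta$, with $q$ of degree $m=u_2-1$. To do so we treat $c$ as one more unknown. Over $k$ the equation reads $\cC\eta=c\,dz/z^2$. By Lemma \ref{count}, its solutions have dimension at most $m$ for each $c\ne0$. For $c=0$ they have dimension at most $m+1$, by the same lemma with $u=0$ and the polynomial $zq$. So Lemma \ref{flat} gives a lifting with $c\in\m$. If $c$ were $0$, we would have $\cC\eta=\lambda\eta$ and a multiple pole at $0$, as $g(0)$ is a unit. Hence $c\ne0$, and the induction continues as before.

Now take $i=n$, and let $\chi$ be the Kummer class of $\prod(z-x^\sharp)^{a_x}$, with the exponents read modulo $p^n$ and with $zw=T^\sharp$. As $\sharp$ is multiplicative it commutes with $\Gamma$, so $\chi$ transforms by $[\psi]$. Up to constants and $p^n$'th powers, the function equals both $\prod(1-x^\sharp z^{-1})^{a_x}$ and $\prod(1-(T/x)^\sharp w^{-1})^{a_x}$. Lemma \ref{kummer}, with $c_j=-\omega_j/j$ modulo $p^n$, shows that $\chi$ reduces to $\bar\chi$. It has order $p^n$; in the exceptional case this is because $\chi_1$ is branched at $0$ and $(ct)^\sharp$. The branch points of $\chi_i$ come from roots of $Q_i$, so there are at most $u_i+1$, resp.\ $u_i+u_i'$, of them.

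Lastly, move $T^\sharp$ and the $\Gamma$-set of branch points slightly, so that they become algebraic over the fraction field of $W(k)$. On the two closed discs this changes the Kummer function by a $p^n$'th power. Proposition \ref{cover} then gives the smoothing.
\end{proof}

\section{The boundary at a wild prime}

We can now prove the main result. For a point $c$ we write $G_c\supset H_c\supset P_c$ for the stabiliser, its subgroup preserving the branches, and the Sylow $p$-subgroup of the latter. The integers $N=|H_c/P_c|$, $u$ and $\res u$ are those defined at the start of Section 1.

\begin{theorem}\label{main}
Let a finite group $G$ act generically freely on a nodal curve $C$ over an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item[i)] Suppose that all stabilisers have cyclic Sylow $p$-subgroups. Then $(C,G)$ has a smoothing of characteristic $0$ if and only if the action is admissible at every node and $u\equiv-1\pmod N$ at every smooth point whose stabiliser is not cyclic.
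\item[ii)] Suppose that the stabilisers of the nodes have cyclic Sylow $p$-subgroups. Then $(C,G)$ has a smoothing of characteristic $p$ if and only if the action is admissible at every node and, at every node $c$ with $P_c\ne1$, either $H_c$ is the centraliser of $P_c$ in $G_c$, or $u>p\res u$ on at least one of the two branches.
\end{enumerate}
\end{theorem}
\begin{proof}
By the local-global principle we may consider one point at a time. If its stabiliser has order prime to $p$, the action is linear, and has a smoothing in either characteristic provided that it is admissible. A smooth point always has the constant smoothing of characteristic $p$.

For the other points we translate the conditions. At a smooth point, $G_c$ is cyclic exactly when $\psi=1$, that is, when $u\equiv0\pmod N$. At a node which is not exceptional, $H_c$ is the centraliser of $P_c$ exactly when $\psi=\varepsilon$. At an exceptional node with $P_c\neq1$ it never is. There $\res u=N$, and division by $\mu_N$ divides the jump by $N$, so the inequality becomes $u_2>2$. Sufficiency therefore follows from Lemma \ref{exc} and Propositions \ref{charp} and \ref{char0}.

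We have seen that admissibility is necessary. For the other conditions we may divide by the subgroup of index $p$ in $P_c$, and so assume that $P_c$ is generated by an element $\sigma$ of order $p$.

The necessity of the congruence in i) is well known. In characteristic $0$, the element $\sigma$ has $u+1$ distinct fixed points in the open disc, and $\mu_N$ permutes them. Either it does so freely, and $N\mid u+1$, or $G_c$ has a fixed point and is cyclic.

Now let $R[[x,y]]/(xy-\pi)$ be a smoothing of characteristic $p$ of a node with jumps $u,u'$, and put $h=\sigma(x)/x-1$. For $|\pi|<r<1$ let $|\ |_r$ be the Gauss norm on the circle $|x|=r$. As $r$ decreases, the exponent of the dominant term of the Laurent series $h$ decreases from $u$ to $-u'$. So $h$ has $u+u'$ zeros on the annulus.

If the node is exceptional we may assume that $N=1$ and $\sigma=\rho^2$, and we must exclude $u=u'=1$. A fixed point of $\sigma$ has multiplicity at least $2$, so there would be just one, of multiplicity $2$. It would be fixed by $\rho$. But in characteristic $2$, if $\rho(s)=s+O(s^2)$ then $\rho^2(s)=s+O(s^3)$, a contradiction.

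Suppose that the node is not exceptional and that the inequality fails on both branches. This means that
\begin{equation}\label{gap}
\text{there is no }j\ne0\text{ with }-u'<j<u,\quad p\mid j,\quad j\equiv u\bmod N .
\end{equation}
We must show that $\psi=\varepsilon$. Choose $r$ at which $h$ has more than one dominant term, with extreme exponents $a<b$. On functions on this circle, $\sigma-1$ has norm $|h|_r<1$, and differs from $hx\,d/dx$ by an operator of norm at most $|h|_r^2$. After rescaling, it thus reduces to a derivation $\partial=\bar h\,s\,d/ds$ of $k[s^{\pm1}]$, where $\bar h$ has extreme exponents $a$ and $b$. From $(\sigma-1)^p=0$ we get $\partial^p=0$. So there is an $f$ with $\partial f\ne0=\partial^2f$, and
\[
\eta=ds/(s\bar h)=d(f/\partial f)
\]
is exact. In particular $a$ and $b$ are prime to $p$. Exchanging the branches if necessary, we assume that $b>0$.

Regard $\Gamma$ as a complement to $P_c$. An element $\gamma$ which preserves the circle conjugates $\sigma$ to a power of itself, and so multiplies $\partial$ and $\eta$ by $\psi(\gamma)^{\pm1}$. This holds for every radius, so $a\equiv b\equiv u\pmod N$. By partial fractions and averaging, $\eta$ has a primitive $F$ with the same eigenvalues, whose poles have order one less than those of $\eta$. Thus $F$ has fewer than $b-a$ poles in $k^\times$, counted with multiplicity.

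By \eqref{gap}, $F-F(\infty)$ vanishes to order $b$ at $\infty$. If $a>0$, then $F$ has fewer than $b$ poles in all, which is absurd. So $a<0$, and by \eqref{gap} again $F-F(0)$ vanishes to order $-a$ at $0$. Counting zeros and poles now gives $F(0)\ne F(\infty)$. It follows that $\mu_N$ fixes $F$, so $\psi$ is trivial on $\mu_N$. Moreover, as $a<0<b$, our circle is the only one on which the norm of $\sigma-1$ is minimal. This norm is the same for all generators of $P_c$, so a reflection in $\Gamma$ preserves the circle. It exchanges $0$ and $\infty$, and so cannot fix $F$. Hence $\psi=\varepsilon$.
\end{proof}

\begin{remark}
Stable curves of genus $g$ with an action of $G$ form a stack of finite type over $\Z$. Let $\mathcal M_g(G)$ be the open substack of smooth curves. For $G$ with cyclic Sylow $p$-subgroups, the theorem determines the generically free points of characteristic $p$ in the closures of $\mathcal M_g(G)_{\mathbf Q}$ and of $\mathcal M_g(G)_{\F_p}$, and hence in the closure of $\mathcal M_g(G)$. When $p\nmid|G|$, both parts reduce to the criterion of \cite{Ek}.
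\end{remark}

Two special cases deserve to be stated. The second is the conjecture of Obus.

\begin{corollary}
i) A generically free action of a cyclic group on a nodal curve is the reduction of an action on a smooth curve of characteristic $0$ if and only if it is admissible.

ii) A faithful action of $\Z/p^n\rtimes\Z/N$ on $k[[x]]$, where $p\nmid N$, lifts to characteristic $0$ if and only if the group is cyclic or $u\equiv-1\pmod N$.
\end{corollary}
\begin{proof}
The first statement is a case of Theorem \ref{main} i), and the second is the local statement at a smooth point established in its proof.
\end{proof}

\section{The hypotheses and some examples}

We first illustrate the difference between the two characteristics.

\begin{example}
Let $p=5$ and $G=PSL_2(\F_5)\cong A_5$. Glue two copies of $\PP^1$ along $\PP^1(\F_5)$, to get a stable curve of genus $5$. The stabiliser of a node is dihedral of order $10$ and preserves the branches. We have $N=2$ and $u=u'=1$, and the action is admissible. The other non-trivial stabilisers have order $3$. By Theorem \ref{main} there is a smoothing of characteristic $0$ but none of characteristic $5$. In characteristic $0$ the orbit of nodes contributes one branch point, of index $5$. So the smooth curve is an $A_5$-cover of the line with indices $(3,3,5)$, which does have genus $5$.
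\end{example}

Next we show that the assumption on the Sylow subgroups is needed. For a $p$-group which preserves the branches of a node, admissibility is automatic. If the group is cyclic, we have seen that smoothings of both characteristics exist.

\begin{proposition}
Every non-cyclic $p$-group $P$ has an action on $k[[x,y]]/(xy)$, preserving the branches and faithful on each, which has no smoothing of characteristic $p$ and, if $p$ is odd, no smoothing at all.
\end{proposition}
\begin{proof}
Choose a quotient $V\cong(\Z/p)^2$ of $P$, and injective homomorphisms $a,b\colon V\to k$ which are not proportional over $k$. Let $g\in V$ act by
\[
1/x\mapsto1/x+a(g),\qquad1/y\mapsto1/y+b(g).
\]
The maximal pro-$p$ Galois group of $k((z))$ is free of infinite rank, so this action is a quotient of an action of $P$ which is faithful on both branches. A smoothing of the latter gives a smoothing of the action of $V$. By the local-global principle, applied to two lines meeting in a point, we get a faithful action of $V$ on a projective line.

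In characteristic $0$ this forces $p=2$. In characteristic $p$, the group $V$ acts by translations, so all $g\ne1$ have the same divisor of fixed points. The elements $g(x)/x-1$ of the normal ring $R[[x,y]]/(xy-\pi)$ then differ by units. Their reductions have linear terms $-a(g)x+b(g)y$, so $a$ and $b$ are proportional, a contradiction.
\end{proof}

\begin{remark}
If instead $a=b$, then $xy=\pi(y-x)$ is an equivariant smoothing over $k[[\pi]]$. The ramification filtrations are the same for all $a$ and $b$. So already for $(\Z/p)^2$, smoothability depends on a continuous invariant, and no criterion in terms of stabilisers and jumps can exist. For non-cyclic $2$-groups in characteristic $0$ we make no claim.
\end{remark}

Finally, without generic freeness the problem is no longer local. Let $\Z/p$ act trivially on a smooth curve of genus $h$, and attach to it an Artin--Schreier curve of genus $g_0>0$ at a fixed point. The node has a local smoothing of characteristic $p$: keep the action on the parameter $x$ of the second curve constant, and put $y=\pi/x$. A global smoothing, however, would have genus $h+g_0$ and a quotient of genus at least $h$. The Hurwitz formula would give $h+g_0-1\ge p(h-1)$, which fails for large $h$. That part of the boundary is not described here; for covers of degree $p$ see \cite{Hi}.

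\end{document}
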